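\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Stationary vacuum spacetimes which are not static]{Complete globally hyperbolic stationary vacuum spacetimes which are not static}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rigidity theorem of Lichnerowicz and Anderson does not extend to globally hyperbolic spacetimes of dimension six or more. In each such dimension we construct geodesically complete, globally hyperbolic vacuum spacetimes which have a uniformly timelike Killing field but are not static. The six-dimensional examples have a Kaluza--Klein end with three large spatial directions. They are obtained by bifurcation, from a self-adjoint elliptic form of the stationary vacuum equations.
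\end{abstract}
\maketitle

\section{Introduction}

A spacetime $(V,g)$ of dimension $n+1$ is \emph{stationary} if it carries an everywhere timelike Killing field $K$. It is \emph{static} if $K$ can be chosen with integrable orthogonal distribution, and \emph{vacuum} if $Ric_g=0$. When $V$ is globally hyperbolic and $K$ is complete, the projection formalism gives
\begin{equation}
g=-e^{2u}(dt+\theta)^2+g_S ,
\end{equation}
where the function $u$, the $1$-form $\theta$ and the Riemannian metric $g_S$ live on the orbit space $S$ of $K$.

In dimension four there are no gravitational solitons. Lichnerowicz [L] proved that a complete, asymptotically flat, stationary vacuum spacetime is Minkowski space. Anderson [A] removed the asymptotic condition: a geodesically complete, chronological, stationary vacuum $4$-manifold is flat. This is why the study of four-dimensional stationary solutions is a study of boundary value problems. In [An], An put the equations in a self-adjoint elliptic form, and showed that the solutions with an inner boundary form a Banach manifold.

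In higher dimensions one must allow the products
\begin{equation}
(\R\times X,\ -dt^2+g_X),\qquad (X,g_X)\text{ complete and Ricci-flat}.
\end{equation}
Up to covering, these are the only geodesically complete \emph{static} vacuum spacetimes, cf.\ [Ca], [R] and [Ch, Theorem 1.2]. For stationary spacetimes, Chen [Ch] points to such a splitting as the best result one can hope for. Cortier and Minerbe [CM, \S4] examine the problem in spacetime dimensions five and six, and explain why the four-dimensional proof does not carry over. We consider it under the strongest of the usual causality conditions:

\medskip
\emph{Is every geodesically complete, globally hyperbolic, stationary vacuum spacetime covered by a product $(1.2)$?}
\medskip

Our main theorem gives a negative answer.

\begin{theorem}
For every $n+1\geq 6$ there is a smooth, simply connected vacuum spacetime $(V,g)$ of dimension $n+1$ such that
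\begin{enumerate}
\item[(i)] $(V,g)$ is geodesically complete and globally hyperbolic;
\item[(ii)] it has a Killing field $K$ with $-C\leq g(K,K)\leq -C^{-1}$ for some $C>0$;
\item[(iii)] it has no nonzero parallel causal vector field.
\end{enumerate}
In particular $(V,g)$ is not of the form $(1.2)$, and it is not static with respect to any Killing field.
\end{theorem}

It is enough to treat dimension six. We start from an explicit Ricci-flat metric $g_X$ on $X=\R^2\times S^3$, which depends on a parameter $p>0$, cf.\ (2.1). Its end is a $T^2$-bundle over the exterior of a ball in $\R^3$, with fibers of bounded size. The Hopf action on $S^3$ is generated by a Killing field $\xi$ with $|\xi|<1$. Therefore the product $\gamma=-dt^2+g_X$ is stationary with respect to each of the fields
$$K_c=\partial_t+c\,\xi,\qquad 0\leq c<1 .$$
We regard the velocity $c$ as a bifurcation parameter.

\begin{theorem}
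Fix $p>0$ sufficiently small. There is $c_*\in(0,1)$, and for each small $\epsilon>0$ there are a number $c_\epsilon$ and a smooth vacuum metric $g_\epsilon=\gamma+h_\epsilon$ on $\R\times X$, with the following properties.
\begin{enumerate}
\item[(a)] $K_{c_\epsilon}$ is a Killing field of $g_\epsilon$, and $c_\epsilon\to c_*$ as $\epsilon\to0$.
\item[(b)] $\|h_\epsilon\|_{C^2}\leq C\epsilon$. On each slice $\{t=\mathrm{const}\}$, the tensor $h_\epsilon$ tends to zero in $C^2$ at infinity and its first derivatives are square integrable.
\item[(c)] $g_\epsilon$ is periodic in $t$, but neither $\partial_t$ nor $\xi$ is a Killing field.
\item[(d)] At some point, no nonzero vector $U$ satisfies $Rm_{g_\epsilon}(U,\cdot,\cdot,\cdot)=0$.
\end{enumerate}
\end{theorem}

The loss of symmetry in (c) is forced. One of the field equations for (1.1) is $\delta(e^{3u}d\theta)=0$, cf.\ [CM]. Since $\theta$ is globally defined, this gives
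$$\int_S e^{3u}\chi^2|d\theta|^2\leq 4\int_S e^{3u}|\theta|^2|d\chi|^2$$
for every cutoff function $\chi$. So $d\theta=0$ as soon as $R^{-2}\int_{B_R}e^{3u}|\theta|^2\to0$. If a metric satisfying (a) and (b) were invariant under $\xi$, it would be invariant under $\partial_t$, and by Hardy's inequality this criterion would apply to $\partial_t$. Thus no ansatz that keeps the Kaluza--Klein circle as a symmetry can produce such examples.

To prove Theorem 1.2, we write the equations in \S2 as the Euler--Lagrange system of a gauge-fixed action. In \S3 we show that the linearized operator acquires a new kernel at a velocity $c_*<1$. The reason is that the negative mode of the Euclidean Schwarzschild metric [GPY], which is responsible for the Gregory--Laflamme instability [GL], binds one unit of momentum along the Hopf fiber. We also show that the part of the kernel which carries no such momentum is pure gauge. In \S4 we construct the nonlinear solutions and remove the gauge term. Some computations are collected in \S5.

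The use of a gauge term compatible with the variational structure follows [An]. The metric $g_X$ is the Euclidean section of a magnetically charged Kaluza--Klein black hole [DM], [GW]. The argument in \S3.3 is a linearized form of the harmonic map uniqueness method [Mz], [W], and the one in \S4.1 is a version of variational bifurcation [Bo], [Ma]. Physically the solutions resemble $Q$-balls [Co], with the Hopf action in place of the phase. Horizonless vacuum solutions with a Kaluza--Klein end were found numerically in [D]. Their helical Killing field involves a rotation of the large dimensions, and so is not timelike near infinity. To our knowledge no globally hyperbolic example as in Theorem 1.1 was known.

\medskip
\emph{Remark.} In view of [A], the only dimension in which the question above remains undecided is five. We do not settle that case.

\section{Background Discussion}

We write $\delta=-\operatorname{div}$ and $\delta^*Y=\frac12L_Y\gamma$. On a Ricci-flat manifold the Lichnerowicz operator is $\Delta_L=\nabla^*\nabla-2\mathring R$, with the conventions of [Be]. Norms of spacetime tensors are taken with respect to $dt^2+g_X$, and $\|\cdot\|$ is the norm of $L^2(X)$.

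\subsection{The static background}

Use Euler angles on $S^3\subset\mathbb C^2$,
$$z_1=\cos\tfrac{\vartheta}{2}\,e^{i(\psi+\varphi)/2},\qquad z_2=\sin\tfrac{\vartheta}{2}\,e^{i(\psi-\varphi)/2},$$
and put $\sigma=d\psi+\cos\vartheta\,d\varphi$ and $g_{S^2}=d\vartheta^2+\sin^2\vartheta\,d\varphi^2$. For $0<p\leq1$ let
$$f=1-\frac1r,\qquad Z=1+\frac pr,\qquad P^2=p(1+p),$$
\begin{equation}
g_X=f\,d\tau^2+Z\Big(\frac{dr^2}{f}+r^2g_{S^2}\Big)+\frac{P^2}{Z}\sigma^2,\qquad r\geq1 .
\end{equation}
If $\tau$ has period $4\pi\sqrt{1+p}$, then $(r,\tau)$ are polar coordinates on $\R^2$, and $g_X$ is a smooth complete metric on $X=\R^2\times S^3$. It is Ricci-flat, cf.\ \S5.1. We also write
\begin{equation}
g_X=N^2d\tau^2+ds^2+a^2g_{S^2}+b^2\sigma^2,
\end{equation}
where $s$ is the distance from the \emph{bolt} $\{r=1\}$. A prime denotes $d/ds$. The functions $N,a,b$ have positive derivative for $s>0$.

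The field $\xi=P^{-1}\partial_\psi$ is Killing. Its flow has period $4\pi P$, and $|\xi|^2=Z^{-1}<1$. The manifold $X$ has bounded geometry, and
\begin{equation}
|\nabla^jRm|\leq C_jr^{-3},\qquad |\nabla^{j+1}\xi|\leq C_jr^{-2}\qquad(j\geq0).
\end{equation}
The constant $C_0$ does not depend on $p$. All other constants may depend on $p$.

On functions of $(r,\vartheta)$ alone we have
\begin{equation}
-\nabla^*\nabla=\frac1{Zr^2}\big[\partial_r\,r(r-1)\partial_r+\Delta_{S^2}\big],
\end{equation}
with $\Delta_{S^2}\leq0$. Hence $\zeta=(r-\frac12)\cos\vartheta$ is a harmonic function on $X$. We set
\begin{equation}
T=\nabla\zeta,\qquad k_0=\nabla^2\zeta=\tfrac12L_Tg_X .
\end{equation}
The field $T$ is bounded and asymptotic to a translation of $\R^3$. The tensor $k_0$ is nonzero, trace-free and divergence-free, and $\Delta_Lk_0=0$. It is $O(r^{-2})$ together with all of its derivatives.

\subsection{Function spaces}

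A tensor on $\R\times X$ along the slice $\{t=0\}$ is a finite collection of tensors on $X$, and $\nabla$ acts on each of them.

\begin{definition}
For tensors of a given type, $\cH$ is the completion of $C_c^\infty$ in the norm $\|\nabla h\|$, and $\cH^*$ is its dual. For symmetric $2$-tensors of $\R\times X$ along $\{t=0\}$, we set
$$\cX=\{h\in\cH:\nabla h\in H^4\},\qquad \cY=\cH^*\cap H^3 .$$
\end{definition}

Let $B_x$ be the ball about $x$ of a fixed radius, smaller than the injectivity radius.

\begin{lemma}
For $h\in\cH$ and $v\in H^3$,
\begin{align}
\|r^{-1}h\|+\sup_x\|h\|_{L^2(B_x)}&\leq C\|\nabla h\|,\\
\|v\otimes h\|&\leq C\|v\|_{H^3}\|\nabla h\| .
\end{align}
\end{lemma}
\begin{proof}
By Kato's inequality we may assume that $h$ is a compactly supported function. The volume form is $Zr^2dr$ times a fixed form in the angles. So the first bound in (2.6) follows from $\int_1^\infty h^2dr\leq4\int_1^\infty(r-1)^2(\partial_rh)^2dr$.

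On the end, the average of $h$ over the $T^2$ fibers is bounded in $L^6$ by the Sobolev inequality of $\R^3$. The difference between $h$ and this average is bounded in $L^2$ by the Poincar\'e inequality of the fibers. This gives the second bound.

Finally $H^3(B_x)\subset L^\infty(B_x)$, because $\dim X=5$. We obtain (2.7) by summing over a cover by such balls with bounded overlap.
\end{proof}

Consequently a tensor $h\in\cX$ is uniformly bounded in $H^5(B_x)\subset C^{2,1/2}(B_x)$, and these local norms tend to zero at infinity.

\subsection{The gauged field equations}

Fix $c\in[0,1)$. We extend each tensor along $\{t=0\}$ to a $K_c$-invariant tensor on $\R\times X$. The covariant derivative $D$ of $\gamma$ then acts by
$$D_i=\nabla_i,\qquad D_t=-cL_\xi .$$
Since $L_\xi$ is skew-adjoint, one can integrate by parts with $D$ over $X$. We have $L_\xi h=\nabla_\xi h+\nabla\xi*h$, where $*$ denotes a contraction. By (2.3) and (2.6), $D$ is bounded from $\cH$ to $L^2$, from $L^2$ to $\cH^*$, and from $\cX$ to $H^4$.

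For $h$ small in $\cX$, let $g=\gamma+h$, let $\Theta=\nabla^g-D$ be the difference of the connections, and let $\mu_g=dvol_g/dvol_\gamma$. Write
$$\bar h=h-\tfrac12(\tr_\gamma h)\gamma,\qquad \beta h=\delta_\gamma\bar h .$$
We define
\begin{align*}
E(c,h)&=-2\int_Xg^{ab}\big(\Theta^i_{aj}\Theta^j_{bi}-\Theta^i_{ab}\Theta^j_{ij}\big)\mu_g,\\
I(c,h)&=E(c,h)+\int_X\langle\beta h,\beta h\rangle_\gamma ,
\end{align*}
where all indices are spacetime indices. Since $Ric_\gamma=0$, the integrand of $E$ differs by a divergence from $-2\mu_g$ times the scalar curvature of $g$. Thus, for compactly supported $k$,
\begin{equation}
dE(c,h)[k]=2\int_X\langle Ein_g,k\rangle_g\,\mu_g .
\end{equation}
Here and below $d$ is the derivative in $h$. We identify functionals with tensors by means of the pairing $\int_X\langle\cdot,\cdot\rangle_\gamma$.

\begin{lemma}
The functional $I$ is smooth near $(0,1)\times\{0\}$ in $(0,1)\times\cX$, and $dI$ is a smooth map into $\cY$. Moreover $dI(c,0)=0$, and the linearization of $dI(c,\cdot)$ at $0$ is
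\begin{equation}
h\mapsto\overline{L_ch},\qquad L_c=\Delta_L+c^2L_\xi^2 .
\end{equation}
Here $\Delta_L$ acts as the Lichnerowicz operator of $X$ on the components $h_{ij}$, and as $\nabla^*\nabla$ on $h_{ti}$ and $h_{tt}$.
\end{lemma}
\begin{proof}
The integrand of $I$ has the form $A(h)*Dh*Dh$, where $A$ is analytic in $h$ with parallel coefficients. Hence
$$dI=D\big(A(h)*Dh\big)+A'(h)*Dh*Dh .$$
Tensors that are uniformly bounded in $H^5(B_x)$ form a Banach algebra, which acts on $H^4$. So the first term lies in $D(H^4)\subset\cY$. The second is a product of two factors in $H^4$. It lies in $H^4$, and it lies in $\cH^*$ by (2.7). The same estimates apply to all derivatives in $(c,h)$.

The Lichnerowicz operator of $\gamma$ is $\Delta_L+D_t^2=L_c$. So the linearization of $2Ric$ is $L_ch-2\delta^*\beta h$. The gauge term of $I$ contributes $2\beta^*\beta h=2\,\overline{\delta^*\beta h}$, which gives (2.9).
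\end{proof}

\subsection{Symmetries}

Let $\Gamma$ be the compact group of isometries of $\gamma$ generated by
$$\tau\mapsto\pm\tau+\text{const},\qquad z_2\mapsto e^{i\alpha}z_2,\qquad (t,z_1,z_2)\mapsto(-t,\bar z_1,\bar z_2).$$
It preserves the slice $\{t=0\}$ and maps $K_c$ to $\pm K_c$. Hence $I$ is $\Gamma$-invariant and $dI$ is $\Gamma$-equivariant. Spaces of invariant tensors carry the superscript $\Gamma$. The tensor $k_0$ is invariant.

We call a tensor \emph{neutral} if $L_\xi h=0$, and \emph{charged} if its average under the flow of $\xi$ is zero. The decomposition into neutral and charged parts is preserved by $\Gamma$ and by $L_c$. By Wirtinger's inequality,
\begin{equation}
\|L_\xi h\|\geq(2P)^{-1}\|h\|\qquad\text{for charged }h .
\end{equation}

\section{The linearized operator}

The aim of this section is the following description of the kernel.

\begin{theorem}
If $p$ is small enough, there is $c_*\in(0,1)$ such that the kernel of $L_{c_*}$ in $\cX^\Gamma$ is
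$$\cK\oplus\R k_0 .$$
Here $\cK$ is a nonzero finite-dimensional space of charged tensors, which are trace-free and have no $t$-components.
\end{theorem}

\subsection{Ellipticity}

We begin with the operator which governs the gauge.

\begin{lemma}
If $W\in\cH$ is a function or a $1$-form on $X$, then $\|L_\xi W\|\leq\|\nabla W\|$. Hence
\begin{equation}
\int_X\langle(\nabla^*\nabla+c^2L_\xi^2)W,W\rangle\geq(1-c^2)\|\nabla W\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
For functions this follows from $|\xi|\leq1$. Let $W$ be a compactly supported $1$-form, and put $w=W(\xi)$. Then $i_\xi dW=L_\xi W-dw$, and $\int\langle L_\xi W,dw\rangle=-\int\delta W\cdot\xi(w)$. Therefore
$$\|dW\|^2\geq\|i_\xi dW\|^2=\|L_\xi W\|^2+2\int_X\delta W\cdot\xi(w)+\|dw\|^2\geq\|L_\xi W\|^2-\|\delta W\|^2 .$$
Since $X$ is Ricci-flat, $\|dW\|^2+\|\delta W\|^2=\|\nabla W\|^2$. The general case follows by density.
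\end{proof}

The quadratic form of $L_c$, with respect to $dt^2+g_X$, is
$$Q_c(h)=\int_X|\nabla h|^2-2\langle\mathring Rh,h\rangle-c^2|L_\xi h|^2 .$$

\begin{lemma}
Let $0\leq c<1$. Then $Q_c$ is the sum of a coercive form and a compact form on $\cH$. The operator $L_c:\cX\to\cY$ is Fredholm of index $0$, and the same holds on $\Gamma$-invariant tensors. If $h\in\cH$ and $L_ch=0$, then $\nabla h\in H^j$ for all $j$.
\end{lemma}
\begin{proof}
We have $|\nabla h|^2-c^2|\nabla_\xi h|^2\geq(1-c^2)|\nabla h|^2$. By (2.3), the remaining terms of the integrand are bounded by $C(r^{-2}|h||\nabla h|+r^{-3}|h|^2)$. They define a compact form, because $h\mapsto r^{-3/2}h$ is compact from $\cH$ to $L^2$ by (2.6) and Rellich's theorem. So $L_c:\cH\to\cH^*$ is Fredholm of index $0$. The other statements follow from the elliptic estimate
\begin{equation}
\|\nabla h\|_{H^{j+1}}\leq C\big(\|L_ch\|_{H^j}+\|\nabla h\|\big),
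\end{equation}
which is proved in \S5.3.
\end{proof}

\subsection{The critical velocity}

\begin{proposition}
If $p$ is small enough, there is $c_*\in(0,1)$ such that $L_{c_*}$ has a nonzero charged element in its kernel in $\cX^\Gamma$.
\end{proposition}
\begin{proof}
We work on the space of charged tensors in $\cH^\Gamma$, on which $L_c$ acts. By (2.3) and (2.10),
$$\|\nabla h\|\geq\big((2P)^{-1}-C\big)\|h\|,\qquad Q_0(h)\geq\|\nabla h\|^2-C\|h\|^2,$$
with $C$ independent of $p$. So $Q_0$ is coercive when $p$ is small.

Next consider the smooth tensors
\begin{equation}
h_0=N^2d\tau^2+ds^2-a^2g_{S^2},\qquad h=r^{-3}(\operatorname{Re}z_1)\,h_0 .
\end{equation}
The tensor $h$ is charged and belongs to $\cH^\Gamma$. The computation in \S5.2 shows that $Q_1(h)$ is a positive multiple of an integral which tends to $-17/240$ as $p\to0$. So for small $p$ we have $Q_c(h)<0$ for some $c<1$.

It follows that $c_*=\sup\{c\geq0:Q_c\geq0\}$ lies in $(0,1)$, and that $Q_{c_*}\geq0$. If $Q_{c_*}$ had no kernel, it would be coercive by Lemma 3.3. Then $Q_c$ would be nonnegative for slightly larger $c$, which contradicts the definition of $c_*$. The kernel lies in $\cX$ by Lemma 3.3.
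\end{proof}

From now on $p$ is fixed as in this proposition.

\subsection{The neutral kernel}

\begin{proposition}
Let $h\in\cH^\Gamma$ be a neutral symmetric $2$-tensor on $X$ with $\Delta_Lh=0$. Then $h$ is a multiple of $k_0$.
\end{proposition}
\begin{proof}
By Lemma 3.3, $h$ is smooth and tends to zero at infinity. Both $\tr h$ and $\delta h$ lie in $\cH$ and are annihilated by $\nabla^*\nabla$, so they vanish. Hence $h$ solves the linearized equation $Ric'(h)=0$.

The tensor $h$ is invariant under the torus generated by $\partial_\tau,\partial_\psi,\partial_\varphi$. It is also invariant under $\tau\mapsto-\tau$ and under $(\psi,\varphi)\mapsto(-\psi,-\varphi)$. On the end, its components in an invariant asymptotically Cartesian frame solve an elliptic system on the exterior of a ball in $\R^3$. The leading part is asymptotic to the Laplacian, and the coefficients of orders one and zero are $O(r^{-2})$ and $O(r^{-3})$. The rescaled interior estimate gives
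\begin{equation}
|h|+r|\nabla h|\to0\qquad\text{as }r\to\infty .
\end{equation}
All of these properties pass to the average of $h$ under $SU(2)$. So we may treat separately the case where $h$ is $SU(2)$-invariant and the case where its average is zero.

\medskip
\emph{Case 1: $h$ is $SU(2)$-invariant.} By symmetry,
$$h=2\big(\alpha_0N^2d\tau^2+\alpha_1ds^2+\alpha_2a^2g_{S^2}+\alpha_3b^2\sigma^2\big).$$
The $\alpha_i$ are smooth even functions of $s$ which tend to zero at infinity, and $\alpha_0(0)=\alpha_1(0)$. Let $Y=\eta\,\partial_s$ with $\eta=\int_0^s\alpha_1$. Then $h-L_Yg_X$ is a variation $(\dot N,\dot a,\dot b)$ within the form (2.2), and $\dot N'(0)=0$. Since $\eta=o(r)$, both $\dot N$ and $\dot b$ tend to zero at infinity.

Such a variation is determined by $\dot a(0)$ and $\dot b(0)$. Indeed, suppose that these vanish, and let $m(s)=\max_{[0,s]}(|\dot a/a|+|\dot b/b|)$. Integrate the equations (5.1) from $s=0$ and linearize. The first equation gives $|\dot N/N|\leq2m$. On bounded intervals the other two give $|(\dot a/a)'|+|(\dot b/b)'|\leq Cs\,m$. So $m=0$ by Gronwall's inequality.

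Now (2.1) belongs to a two-parameter family of smooth Ricci-flat metrics. Take $f=1-r_0/r$ and $P^2=p(r_0+p)$, and rescale $\tau$ so that its period stays fixed. In this family
$$\big(a^2,b^2\big)\big|_{s=0}=\big(r_0(r_0+p),\ r_0p\big),\qquad \big(N^2,b^2\big)\big|_{s=\infty}=\big(C\,r_0(r_0+p),\ p(r_0+p)\big).$$
Both maps are local diffeomorphisms in $(r_0,p)$. By the first, $(\dot N,\dot a,\dot b)$ is tangent to the family. By the second, it is zero. Thus $h=L_Yg_X$. The condition $\tr h=0$ reads $(Na^2b\,\eta)'=0$, so $\eta=0$ and $h=0$.

\medskip
\emph{Case 2: $h$ has zero average under $SU(2)$.} On the open set $X^\circ=\{r>1,\ 0<\vartheta<\pi\}$ write $g_X=G+q$. Here $G$ is the Gram matrix of $(\partial_\tau,\partial_\psi,\partial_\varphi)$, and $q$ is the metric on the two-dimensional orbit space. By symmetry $h=\dot G+\dot q$ has the same block form. Put
$$\Lambda=r(r-1),\qquad \Upsilon=\Lambda+\tfrac14\sin^2\vartheta,\qquad \rho=P^{-1}\sqrt{\det G}=\sqrt\Lambda\,\sin\vartheta .$$
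Then $(\rho,\zeta)$ are Weyl coordinates. For a suitable orientation,
$$\star_qd\rho=d\zeta,\qquad q=e^{2\nu}(d\rho^2+d\zeta^2),\qquad e^{2\nu}=Zr^2/\Upsilon .$$
The function $\Upsilon$ vanishes only at the two corners $r=1$, $\vartheta\in\{0,\pi\}$. Near them it is comparable to the square of the distance to the corner. Note also that $\rho\leq\Upsilon$.

We recall the vacuum equations for metrics of this block form. They say that $\star_qd\rho$ is closed, that
\begin{equation}
\operatorname{div}_q(\rho\,G^{-1}dG)=0,
\end{equation}
and that, in Weyl coordinates, $d\nu$ is a given expression in $\rho$, $G$ and $dG$. Equation (3.5) says that $G$ is a harmonic map from $\R^3$ minus the axis $\{\rho=0\}$ into the space of positive definite matrices. This space has nonpositive curvature for the metric $|dG|^2=\tr(G^{-1}dG)^2$.

The variation of $\rho$ is $\dot\rho=w\rho$, where $w=\frac12\tr(G^{-1}\dot G)$. The variation of $\star_qd\rho$ is closed, so it equals $d\dot\zeta$ for a function $\dot\zeta$ on the orbit space. The surfaces orthogonal to the orbits are totally geodesic, so $|dw|\leq C|\nabla h|$. Hence
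\begin{equation}
|d\dot\rho|+|d\dot\zeta|\leq C\big(|h||d\rho|+\rho|\nabla h|\big).
\end{equation}
The right side tends to zero at infinity by (3.4), and it is $O(\sqrt\Upsilon)$ near the corners.

We claim that $\dot\zeta$ takes the same value at the two corners. For each metric $g_X+\epsilon h$, smoothness forces the normal derivative of $|\partial_\tau|$ along the bolt to equal $2\pi$ divided by the period of $\tau$. So the integral of $\star_qd\rho$ from one corner to the other is a fixed constant times the volume of the bolt. The first variation of this volume is zero, because the bolt is an $SU(2)$-orbit and $h$ has zero average. This proves the claim. We normalize $\dot\zeta$ to vanish at the corners, and obtain
\begin{equation}
\dot\zeta=O(\Upsilon)\ \text{ near the corners},\qquad \dot\zeta=o(r)\ \text{ at infinity}.
\end{equation}

Let $Y=\dot\rho\,\partial_\rho+\dot\zeta\,\partial_\zeta$ on $X^\circ$. Then $h-L_Yg_X$ solves the linearized equations, and it changes neither $\rho$ nor $\star_qd\rho$. So it has the form $J+2\dot\nu\,q$, where $J=\dot G-Y(G)$. By (3.5), $J$ is a Jacobi field along the harmonic map $G$. Therefore $|J|^2=\tr(G^{-1}J)^2$ is subharmonic on $\R^3$ minus the axis. Direct computation gives
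\begin{align*}
Y(r)&=\frac{\Lambda}{\Upsilon}\Big[w\,(r-\tfrac12)\sin^2\vartheta+\dot\zeta\cos\vartheta\Big],\\
Y(\vartheta)&=\frac{\sin\vartheta}{\Upsilon}\Big[w\,\Lambda\cos\vartheta-(r-\tfrac12)\dot\zeta\Big],\\
|Y(G)|^2&=(Y\log f)^2+(Y\log Z)^2+\big(Y\log(Zr^2\sin^2\vartheta)\big)^2+\frac{2P^2}{Z^2r^2}Y(\vartheta)^2 .
\end{align*}
By (3.7), the functions $rY(r)/\Lambda$ and $Y(\vartheta)/\sin\vartheta$ are bounded and tend to zero at infinity. So the same is true of $|J|$. A line is a removable set for bounded subharmonic functions on $\R^3$, and the maximum principle gives $J=0$.

It follows that $\dot\nu$ is constant. On $\{\vartheta=\pi/2\}$ the tensor
$$L_Yq=2Y(\nu)\,q+2e^{2\nu}(d\rho\,d\dot\rho+d\zeta\,d\dot\zeta)$$
tends to zero at infinity, and so does $h$. Thus $\dot\nu=0$, and $h=L_Yg_X$ on $X^\circ$.

The equations $\tr h=0$ and $\delta h=0$ now give $\delta Y^\flat=0$ and $\delta dY^\flat=0$. The second says that $\rho\star_qdY^\flat$ is constant. By (3.6), the differential of $Y^\flat=e^{2\nu}(\dot\rho\,d\rho+\dot\zeta\,d\zeta)$ is bounded near a point with $\vartheta=0$ and $r>1$. So the constant is zero, and $Y=\nabla F$ for a harmonic function $F(r,\vartheta)$ on $X^\circ$.

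The field $Y$ is locally bounded on $X$, and $|Y|=o(r)$. Since $X\setminus X^\circ$ has codimension two, $F$ extends to a harmonic function on $X$, with $F=o(r^2)$. Expand $F$ in Legendre polynomials $\mathsf P_l(\cos\vartheta)$. By (2.4), the $l$-th coefficient is a multiple of $\mathsf P_l(2r-1)$, which grows like $r^l$. So only $l=0,1$ occur, and $F$ is an affine function of $\zeta$. Therefore $h=2\nabla^2F$ is a multiple of $k_0$.
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
Take $c_*$ from Proposition 3.4, and let $h\in\cX^\Gamma$ satisfy $L_{c_*}h=0$. The components $h_{tt}$ and $h_{ti}$, and the trace of $h_{ij}$, are annihilated by $\nabla^*\nabla+c_*^2L_\xi^2$. They vanish by Lemma 3.2. The neutral part of $h$ is a multiple of $k_0$ by Proposition 3.5. The charged parts form the space $\cK$, which is nonzero by Proposition 3.4 and finite-dimensional by Lemma 3.3.
\end{proof}

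\section{Bifurcation Theorem}

We give $\cK$ the Euclidean norm $|k|_{\cK}=\|L_\xi k\|$.

\begin{theorem}
For each small $\epsilon>0$ there are $c_\epsilon\in(0,1)$, a smooth tensor $h_\epsilon\in\cX^\Gamma$, and $k_\epsilon\in\cK$ with $|k_\epsilon|_\cK=1$, such that the $K_{c_\epsilon}$-invariant metric $\gamma+h_\epsilon$ is Ricci-flat and
\begin{equation}
c_\epsilon=c_*+O(\epsilon),\qquad \|h_\epsilon-\epsilon k_\epsilon\|_\cX=O(\epsilon^2).
\end{equation}
\end{theorem}

We first solve the gauged equations up to one Lagrange multiplier, which accounts for the translation $T$. We then show that both the multiplier and the gauge term vanish.

\subsection{Reduction to finite dimensions}

Choose a compactly supported function $\chi(r)\geq0$ such that the functional
$$\ell(h)=\int_X\langle h,\chi k_0\rangle_\gamma$$
satisfies $\ell(k_0)=1$. It vanishes on charged tensors. Let
$$\mathcal Z=\R\,\chi k_0\oplus L_\xi^2\cK\subset\cY^\Gamma,$$
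and let $\mathcal U\subset\cX^\Gamma$ be the annihilator of $\mathcal Z$. The pairing between $\mathcal Z$ and $\cK\oplus\R k_0$ is nondegenerate, so
$$\cX^\Gamma=\cK\oplus\R k_0\oplus\mathcal U .$$

The operator (2.9) is symmetric, being a Hessian. It has index zero by Lemma 3.3, since $h\mapsto\bar h$ is invertible. At $c=c_*$ its range is therefore the annihilator of $\cK\oplus\R k_0$, and it induces an isomorphism $\mathcal U\to\cY^\Gamma/\mathcal Z$. By the implicit function theorem there is a smooth map $v(c,k)\in\mathcal U$, defined near $(c_*,0)\in\R\times\cK$, such that
$$dI\big(c,k+v(c,k)\big)\in\mathcal Z,\qquad v(c,0)=0 .$$
Elements of $\cK$ are trace-free. So for $k\in\cK$,
\begin{equation}
\overline{L_ck}=(c^2-c_*^2)L_\xi^2k\in\mathcal Z,
\end{equation}
which shows that $v(c,k)=O(|k|_\cK^2)$.

Define $\Phi(c,k)=I(c,k+v(c,k))$. Elements of $\cK$ have no $t$-components, so (4.2) gives
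$$\Phi(c,k)=-\tfrac12(c^2-c_*^2)|k|_\cK^2+O(|k|_\cK^3).$$
Suppose that $\partial_k\Phi(c,k)=0$, and put $h=k+v(c,k)$. Then $dI(c,h)$ lies in $\mathcal Z$ and also vanishes on $\cK$. Hence
\begin{equation}
dI(c,h)=\lambda\,\ell\qquad\text{for some }\lambda\in\R .
\end{equation}
This is an identity in $\cY$, so it holds against all test tensors, invariant or not.

To find such points, let $e$ range over the unit sphere of $\cK$, and consider
$$\Psi_\epsilon(c,\mu,e)=\epsilon^{-2}\Phi(c,\epsilon\mu e)+\tfrac12c^2 .$$
This function extends smoothly to $\epsilon=0$, where it equals $\frac12(c_*^2-c^2)\mu^2+\frac12c^2$. For every $e$, the point $(c,\mu)=(c_*,1)$ is a critical point of $\Psi_0$ in the variables $(c,\mu)$. The Hessian there has determinant $-4c_*^2\neq0$.

So for small $\epsilon$ the equations $\partial_c\Psi_\epsilon=\partial_\mu\Psi_\epsilon=0$ have a solution $(c,\mu)=(c_*,1)+O(\epsilon)$, which depends smoothly on $e$. Substitute it into $\Psi_\epsilon$, and let $k_\epsilon$ be a point of the sphere at which the resulting function is largest. This gives a critical point of $\Psi_\epsilon$ in all three variables. In particular $\partial_k\Phi=0$ at $(c,\epsilon\mu k_\epsilon)$. We obtain a solution $(c_\epsilon,h_\epsilon)$ of (4.3) which satisfies (4.1).

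\subsection{Removing the gauge}

\begin{lemma}
If $(c,h)$ solves $(4.3)$ and is close enough to $(c_*,0)$, then $h$ is smooth, $\beta h=0$, $\lambda=0$, and $Ric_{\gamma+h}=0$.
\end{lemma}
\begin{proof}
Equation (4.3) is a quasilinear system of second order. Its principal part is close to that of (2.9), so it is elliptic. Since $h\in C^{2,1/2}$, it follows that $h$ is smooth.

Put $g=\gamma+h$ and $W=\beta h\in H^4$. Let $Y$ be a $K_c$-invariant vector field on $\R\times X$ with compact support in $X$. By (2.8) and the contracted Bianchi identity, $dE(c,h)[L_Yg]=0$. Moreover $\beta L_Y\gamma=(\nabla^*\nabla+c^2L_\xi^2)Y^\flat$. Testing (4.3) with $L_Yg$, we get
\begin{equation}
2\int_X\langle W,\beta L_Y\gamma\rangle_\gamma+2\int_X\langle W,\beta L_Yh\rangle_\gamma=\lambda\,\ell(L_Yg).
\end{equation}
Integration by parts bounds the second integral by $C\|\nabla W\|\,\|L_Yh\|$.

By density, (4.4) holds for $Y\in H^2$. Take $Y$ to be the vector field dual to $W$ with respect to $dt^2+g_X$. By Lemma 3.2, the first integral is at least $(1-c^2)\|\nabla W\|^2$. By Lemma 2.2,
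$$\|L_Yh\|\leq C\|h\|_\cX\|\nabla W\|,\qquad|\ell(L_Yg)|\leq C\|\nabla W\| .$$
If $\|h\|_\cX$ is small, we conclude that
\begin{equation}
\|\nabla W\|\leq C|\lambda| .
\end{equation}

The identity (4.4) also holds for $Y=T$. To see this, let $\chi_R(r)$ be a standard cutoff function at scale $R$. The tensor $L_Tg=2k_0+L_Th$ lies in $H^1$, and
$$L_{\chi_RT}\,g=\chi_RL_Tg+d\chi_R\otimes g(T,\cdot)+g(T,\cdot)\otimes d\chi_R .$$
The last two terms are supported in a set of volume $O(R^3)$. Their covariant derivatives are bounded by $CR^{-2}+CR^{-1}(|\nabla T|+|\nabla h|)$. So $L_{\chi_RT}\,g\to L_Tg$ in $\cH$. Both sides of (4.4) are continuous functionals of $L_Yg\in\cH$, so we may pass to the limit.

Since $\beta k_0=0$ and $\|L_Th\|\leq C\|h\|_\cX$, the identity for $Y=T$ gives
$$|\lambda|\,\big|2+\ell(L_Th)\big|\leq C\|h\|_\cX\|\nabla W\| .$$
For small $h$, this and (4.5) force $\lambda=0$ and $W=0$. Then (4.3) reads $dE(c,h)=0$, that is, $Ein_g=0$.
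\end{proof}

This completes the proof of Theorem 4.1.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem 1.2]
Let $g_\epsilon=\gamma+h_\epsilon$ be as in Theorem 4.1. The flow of $K_{c_\epsilon}$ preserves $dt^2+g_X$. So (a) and (b) follow from (4.1) and \S2.2.

For (c), the flow of $K_{c_\epsilon}$ for time $4\pi P/c_\epsilon$ is a translation in $t$. Also $L_{\partial_t}g_\epsilon=-c_\epsilon L_\xi h_\epsilon$, and this is nonzero by (4.1).

For (d), we first determine the nullity of $Rm_\gamma$ at a point with $r>1$. Let $e_0=N^{-1}\partial_\tau$. The Jacobi operator of $e_0$ on its orthogonal complement in $TX$ has the eigenvalues
$$-\frac{N''}{N},\qquad-\frac{N'a'}{Na}\ \text{(twice)},\qquad-\frac{N'b'}{Nb}.$$
The last three are negative and the sum is zero, so none of them vanishes. Hence $Rm_{g_X}$ has no nullity, and the nullity of $Rm_\gamma$ is $\R\partial_t$.

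Suppose that (d) fails along a sequence $\epsilon_j\to0$. After passing to a subsequence, $h_{\epsilon_j}/\epsilon_j\to k$ in $\cX$, for some nonzero $k\in\cK$. By (2.10) we can choose a point with $r>1$ at which $L_\xi^2k\neq0$. At this point let $U_j$ be a unit vector in the nullity of $Rm_{g_{\epsilon_j}}$. A subsequence converges to $\pm\partial_t$. We have
$$Rm_{g_{\epsilon_j}}=Rm_\gamma+\epsilon_jRm'(k)+o(\epsilon_j),\qquad Rm_\gamma(\cdot,\cdot,\partial_t,\cdot)=0 .$$
Evaluate on $(U_j,x,\partial_t,x)$ with $x$ tangent to $X$, divide by $\epsilon_j$, and take the limit. This gives $Rm'(k)(\partial_t,x,\partial_t,x)=0$. But $k$ has no $t$-components, so up to sign the left side equals
$$\tfrac12D_t^2k(x,x)=\tfrac12c_*^2\,(L_\xi^2k)(x,x).$$
Since $x$ is arbitrary, this contradicts the choice of the point.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Fix a small $\epsilon$. Let $V=\R\times X\times\R^{n-5}$, let $g$ be the product of $g_\epsilon$ with the Euclidean metric, and let $K=K_{c_\epsilon}$. Then $V$ is simply connected and $Ric_g=0$. Since $\gamma(K,K)=-1+c_\epsilon^2/Z$ and $c_\epsilon\to c_*<1$, statement (ii) follows from (b).

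By (ii) and (b), the Riemannian metric
$$\hat g=g+\frac{2}{|g(K,K)|}\,g(K,\cdot)\otimes g(K,\cdot)$$
is uniformly equivalent to the complete product Riemannian metric of $V$. Along a geodesic of $g$ with velocity $U$, the quantities $g(U,U)$ and $g(U,K)$ are constant. So $\hat g(U,U)$ is bounded, and the geodesic is defined for all values of its parameter.

Again by (b), $t$ is strictly monotone along causal curves. Their spatial speed with respect to $t$ is at most $2$. The spatial factor is complete, so $t$ takes every real value on an inextendible causal curve. Thus the level sets of $t$ are Cauchy surfaces, which proves (i).

A parallel vector field lies in the nullity of the curvature tensor. At the point given by (d), this nullity is the tangent space of $\R^{n-5}$, which is spacelike. This proves (iii), and so $(V,g)$ is not of the form (1.2).

Finally, [Ch, Theorem 1.2] states that the universal cover of a geodesically complete vacuum spacetime is of the form (1.2) whenever the spacetime has a timelike Killing field with integrable orthogonal complement. So $(V,g)$ has no such Killing field.
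\end{proof}

\section{Appendix}

\subsection{The Ricci curvature of $g_X$}

For a metric of the form (2.2), the Ricci tensor vanishes along the level sets of $s$ exactly when
\begin{equation}
\begin{gathered}
(a^2b\,N')'=0,\qquad
\frac{(Na^2b\,a'/a)'}{Na^2b}=\frac1{a^2}-\frac{b^2}{2a^4},\qquad
\frac{(Na^2b\,b'/b)'}{Na^2b}=\frac{b^2}{2a^4}.
\end{gathered}
\end{equation}
For (2.1) we have $N^2=f$, $a^2=r(r+p)$ and $b^2=P^2r/(r+p)$. With $\Lambda=r(r-1)$, one finds
$$\Lambda\,\partial_r\log N=\tfrac12,\qquad \partial_r(\Lambda\,\partial_r\log a)=1-\frac{P^2}{2(r+p)^2},\qquad\partial_r(\Lambda\,\partial_r\log b)=\frac{P^2}{2(r+p)^2}.$$
By (2.4) these are the equations (5.1).

Thus $Ric=\omega\,ds^2$ for a function $\omega(s)$. The Bianchi identity shows that $\omega\,(Na^2b)^2$ is constant. Since $N(0)=0$, we get $\omega=0$. The two-parameter family used in \S3.3 is obtained from (2.1) by scaling.

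\subsection{The test tensor}

Take an orthonormal frame with $e_0=N^{-1}\partial_\tau$, $e_1=\partial_s$, with $e_2,e_3$ horizontal on $S^3$, and with $e_4=b^{-1}\partial_\psi$. In this frame the tensor $h_0$ of (3.3) is $\operatorname{diag}(1,1,-1,-1,0)$. We have $|h_0|^2=4$, $L_\xi h_0=0$, and
\begin{align*}
|\nabla h_0|^2&=16\Big(\frac{a'}a\Big)^2+\frac{b^2}{a^4}+2\Big(\frac{b'}b\Big)^2,\\
\langle\mathring Rh_0,h_0\rangle&=2\,(K_{01}+K_{23}-2K_{02}-2K_{12}).
\end{align*}
The sectional curvatures which occur here are
$$K_{01}=-\frac{N''}N,\quad K_{02}=-\frac{N'a'}{Na},\quad K_{12}=-\frac{a''}a,\quad K_{23}=\frac{1-a'^2}{a^2}-\frac{3b^2}{4a^4}.$$
Put $\mathcal V=\frac14|\nabla h_0|^2-\frac12\langle\mathring Rh_0,h_0\rangle$. Then $|\mathcal V|\leq Cr^{-2}$ uniformly in $p$. As $p\to0$, the curvatures $K_{01}$ and $K_{23}$ tend to $r^{-3}$, while $K_{02}$ and $K_{12}$ tend to $-\frac12r^{-3}$. Hence
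$$\mathcal V\to\frac{4f}{r^2}-\frac4{r^3}.$$

The function $y=\operatorname{Re}z_1$ is an eigenfunction of the round metric $g_{S^2}+\sigma^2$, with eigenvalue $\frac34$, and $\partial_\psi^2y=-\frac14y$. Therefore, on each sphere $\{r,\tau=\text{const}\}$,
$$\int|dy|^2-(\xi y)^2=\Big(\frac1{2a^2}+\frac1{4b^2}-\frac1{4P^2}\Big)\int y^2=\Big(\frac1{2Zr^2}+\frac1{4(1+p)r}\Big)\int y^2 .$$
Since $|h_0|$ is constant, $|\nabla(wh_0)|^2=4|dw|^2+w^2|\nabla h_0|^2$ for every function $w$. So for $h=r^{-3}yh_0$, the number $Q_1(h)$ is a positive multiple of
$$\int_1^\infty\Big[\frac{9f}{Zr^2}+\frac1{2Zr^2}+\frac1{4(1+p)r}+\mathcal V\Big]\,Zr^{-4}\,dr .$$
By dominated convergence, as $p\to0$ this integral tends to
$$\int_1^\infty\Big[\frac{9f}{r^6}+\frac1{2r^6}+\frac1{4r^5}+\frac{4f}{r^6}-\frac4{r^7}\Big]dr=\frac3{10}+\frac1{10}+\frac1{16}+\frac2{15}-\frac23=-\frac{17}{240}.$$

\subsection{Proof of the estimate (3.2)}

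The principal symbol of $L_c$ at a covector $\eta$ is the scalar $|\eta|^2-c^2\eta(\xi)^2\geq(1-c^2)|\eta|^2$. So $L_c$ is uniformly elliptic.

On a ball $B=B_x$, take the frame obtained by radial parallel transport. By (2.3), its covariant derivatives of all orders are $O(r^{-3})$. Let $h_B$ be the tensor whose components in this frame are the means of those of $h$ over $B$. By (2.3) and the Poincar\'e inequality,
$$\|h-h_B\|_{L^2(B)}+\|L_ch_B\|_{H^j(B)}+\|\nabla h_B\|_{H^{j+1}(B)}\leq C\big(\|\nabla h\|_{L^2(B)}+\|r^{-1}h\|_{L^2(B)}\big).$$
Apply the interior elliptic estimate to $h-h_B$ on the concentric ball of half the radius. Summing the squares over a cover with bounded overlap, and using (2.6), we obtain (3.2).

\begin{thebibliography}{GPY}

\bibitem[An]{An} Z. An, \emph{Elliptic boundary value problems for the stationary vacuum spacetimes}, arXiv preprint, February 2018.

\bibitem[A]{A} M. T. Anderson, \emph{On stationary vacuum solutions to the Einstein equations}, Ann. Henri Poincar\'e \textbf{1} (2000), 977--994.

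\bibitem[Be]{Be} A. L. Besse, \emph{Einstein Manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} R. B\"ohme, \emph{Die L\"osung der Verzweigungsgleichungen f\"ur nichtlineare Eigenwertprobleme}, Math. Z. \textbf{127} (1972), 105--126.

\bibitem[Ca]{Ca} J. S. Case, \emph{The nonexistence of quasi-Einstein metrics}, Pacific J. Math. \textbf{248} (2010), 277--284.

\bibitem[Ch]{Ch} B.-L. Chen, \emph{On stationary solutions to the vacuum Einstein field equations}, arXiv:1606.00543.

\bibitem[Co]{Co} S. Coleman, \emph{$Q$-balls}, Nuclear Phys. B \textbf{262} (1985), 263--283.

\bibitem[CM]{CM} J. Cortier and V. Minerbe, \emph{On complete stationary vacuum initial data}, arXiv:1402.0690.

\bibitem[D]{D} O. J. C. Dias, T. Ishii, K. Murata, J. E. Santos and B. Way, \emph{Gregory--Laflamme and superradiance encounter black resonator strings}, arXiv:2212.01400.

\bibitem[DM]{DM} P. Dobiasch and D. Maison, \emph{Stationary, spherically symmetric solutions of Jordan's unified theory of gravity and electromagnetism}, Gen. Relativity Gravitation \textbf{14} (1982), 231--242.

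\bibitem[GW]{GW} G. W. Gibbons and D. L. Wiltshire, \emph{Black holes in Kaluza--Klein theory}, Ann. Physics \textbf{167} (1986), 201--223.

\bibitem[GL]{GL} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. \textbf{70} (1993), 2837--2840.

\bibitem[GPY]{GPY} D. J. Gross, M. J. Perry and L. G. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D \textbf{25} (1982), 330--355.

\bibitem[L]{L} A. Lichnerowicz, \emph{Th\'eories relativistes de la gravitation et de l'\'electromagn\'etisme}, Masson, Paris, 1955.

\bibitem[Ma]{Ma} A. Marino, \emph{La biforcazione nel caso variazionale}, Confer. Sem. Mat. Univ. Bari \textbf{132} (1973).

\bibitem[Mz]{Mz} P. O. Mazur, \emph{Proof of uniqueness of the Kerr--Newman black hole solution}, J. Phys. A \textbf{15} (1982), 3173--3180.

\bibitem[R]{R} M. Reiris, \emph{On static solutions of the Einstein--scalar field equations}, Gen. Relativity Gravitation \textbf{49} (2017).

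\bibitem[W]{W} G. Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. \textbf{43} (1990), 903--948.

\end{thebibliography}
\end{document}
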